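\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.7cm]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\bP}{\mathbf P}
\newcommand{\om}{\omega}
\newcommand{\ve}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\wick}[1]{{:}\,#1\,{:}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Hess}{Hess}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\title{\bf Nonperturbative Quantum Field Theory on Quantum Spacetime:\\ Asymptotic Completeness and Unitarity of the $S$ Matrix}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent{\small{\bf Abstract.}
We develop the scattering theory of the massive scalar field on four dimensional Quantum Spacetime with the polynomial interaction proposed by Doplicher, Morsella and Pinamonti. We work without adiabatic cutoff and outside perturbation theory. For every energy $E$, and all couplings below a threshold depending on $E$, we prove that the theory is asymptotically complete up to $E$: each state of energy at most $E$ is both an incoming and an outgoing scattering state of a single species of bosons. The energy range may contain any number of production thresholds, and may extend beyond the Planck energy. The $S$ matrix is unitary in this range. It differs from the identity for the quartic interaction, and it produces particles for interactions of higher degree. Its matrix elements between wave packets with distinct velocities have an asymptotic expansion to all orders in the coupling constant. Neither local commutativity nor Lorentz invariance, which both fail in this model, is needed.}

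\section{Introduction}

Gravity limits the accuracy with which an event can be localized, since the energy required by a very sharp measurement would hide the measured region behind a horizon. Doplicher, Fredenhagen and Roberts \cite{DFR} turned this remark into a model of Quantum Spacetime (QST), whose coordinates obey
\[
[q_\mu,q_\nu]=i\la^2Q_{\mu\nu},
\]
with $\la$ of the order of the Planck length. The role of points is played by the states of optimal localization, which are Gaussians of width $\la$. Interactions built from these states are ultraviolet finite \cite{BDFP}. Doplicher, Morsella and Pinamonti \cite{DMP} took as interaction density a power of the field evaluated in such a state. They proved that the vacuum expectation values have an adiabatic limit at each order of perturbation theory. Bykov \cite{By} proved the corresponding result for a class of nonlocal Hamiltonians, and announced a perturbative treatment of the $S$ matrix.

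The first question left open in \cite{DMP} is whether this nonlocal theory has a scattering theory once the adiabatic cutoff is removed. The unitarity of the $S$ matrix, which guided the construction of the model, is established there for formal power series and at fixed cutoff. In the physical theory unitarity is expected to follow from \emph{asymptotic completeness}, the property that every state is a scattering state.

This property is poorly understood even on commutative spacetime, see \cite{DyG,HPR}. It is known when the interaction is confined to a bounded region \cite{DeG}, and in two dimensional models with factorizing $S$ matrix \cite{Le}, where no particles are produced. At weak coupling it is known for $N$-body Schr\"odinger operators \cite{IO} and for certain Hamiltonians defined on Fock space \cite{BM}. A translation invariant interaction which polarizes the vacuum is not of this kind. For the weakly coupled $P(\varphi)_2$ models completeness was proved in the two-particle region by Spencer and Zirilli \cite{SZ}, and in the three-particle region by Combescure and Dunlop \cite{CD}; for the programme of extending their method to more particles see \cite{IM}. For gapped lattice systems scattering states have been constructed \cite{BF,Ya,BDN}, but these works leave their completeness open.

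Here we prove asymptotic completeness for the model of \cite{DMP} with an arbitrary number of particles. Let the interaction be any polynomial bounded from below, and let $E$ be any energy. Our main result, Theorem \ref{th:main}, states that for couplings $0\le g\le g_E$ the incoming and outgoing wave operators map the Fock states of energy at most $E$ unitarily \emph{onto} the states of energy at most $E$ of the interacting theory in infinite volume. The $S$ matrix is therefore unitary on these states, thresholds included. In Theorem \ref{th:pert} we show that it has a perturbative expansion to all orders and we compute the first order. For the $\varphi^6$ interaction, for instance, two particles turn into four with positive probability. We do not know of an earlier proof of completeness with arbitrarily many particles for a translation invariant field theory having both vacuum polarization and particle production.

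The proof does not use Bethe--Salpeter kernels, and it has three steps. We first show that a state of bounded energy is detected by polynomials of bounded degree in the time zero field. A property of this type was obtained for $P(\varphi)_2$ by Glimm, Jaffe and Spencer \cite{GJS} from an $n$-particle cluster expansion. We derive it from convexity, by induction on the energy. Next we construct a map from Fock space into the physical Hilbert space which intertwines the free and the interacting dynamics, up to an error supported where two particles are close. Following Barata and Fredenhagen \cite{BF}, we use Euclidean clustering in place of locality. Such a map suffices for the existence of scattering states. Completeness needs more, namely an effective interaction which is of short range both in the initial and in the final configuration. The third step rests on the observation that our map can be corrected to an exact isometry without spoiling its error term. The effective interaction is then self-adjoint, so that decay on one side implies decay on both. At this point the theory of smooth perturbations of Kato \cite{Ka} applies, much as in the work of Iorio and O'Carroll \cite{IO}.

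The limits of the result should be stated. The threshold $g_E$ depends on $E$ and on $\la$, and we do not prove completeness at all energies for one fixed coupling. The $S$ matrix is defined by the large time behaviour of the translation invariant theory, in the manner of Haag and Ruelle \cite{Ha,Ru}. We do not claim that the unrenormalized cutoff $S$ matrices of \cite{DMP} converge to it.

Section \ref{se:model} recalls the model and describes its vacuum representation. The states of bounded energy are studied in Section \ref{se:wick}, and the one-particle states in Section \ref{se:one}. Asymptotic completeness is proved in Section \ref{se:ac}, and the expansion of the $S$ matrix in Section \ref{se:pert}. Two appendices contain estimates obtained by standard methods, on the connected correlation functions and on the free evolution.

\section{Brief review of the model and of its vacuum representation}\label{se:model}

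We choose units in which the mass of the free field $\varphi$ is one, and set
\[
\om(p)=\sqrt{1+|p|^2},\qquad \rho(p)=e^{-\la^2(|p|^2+1/2)},\qquad \sigma=\frac{\rho}{\sqrt{2\om}},\qquad p\in\R^3 .
\]
Functions of $p$ act as Fourier multipliers. We write $\cF$ for the symmetric Fock space, $\Gamma$ and $d\Gamma$ for second quantization, and $H_\om=d\Gamma(\om)$. The momentum operator is denoted by $\bP$ in every space.

\subsection{The interaction}

The free field evaluated in the state optimally localized at $(t,x)$ is $\varphi_\la(t,x)=(\rho\varphi(t,\cdot))(x)$. Its two-point function is the propagator $\Delta_{+,\la}$ of \cite{DMP}. The $S$ matrix of \cite[Sec.~4]{DMP} is the Dyson series of the Hamiltonian
\begin{equation}\label{eq:ham}
H_\om+g\int\kappa(t,x)\,\wick{P(\varphi_\la(0,x))}\,dx ,
\end{equation}
where $\kappa$ is the adiabatic cutoff, $g\ge0$, and $P$ is a monomial. We allow $P(\xi)=\sum_jc_j\xi^j$ to be any real polynomial bounded from below. As $\Delta_{+,\la}(0)$ is finite, the normal ordered polynomial in \eqref{eq:ham} is an ordinary polynomial $U(\varphi_\la)$ with the same leading term. Hence $U$ and $U''$ are bounded from below.

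The parameters $\la$ and $P$ are fixed throughout. Positive constants $C,c$ may depend on them and on the energy and the particle number under consideration, but not on $g$ or on the volume. We write $o(1)$ for a quantity which tends to zero with $g$, uniformly in the volume.

\subsection{The adiabatic limit at imaginary time}

The vacuum is selected by evolution in imaginary time. Let $\xi(z)$, $z=(t,x)\in\R^4$, be the centred Gaussian field with covariance
\[
D_\infty(t,x)=\Delta_{+,\la}(-i|t|,x)=\int\frac{dp}{(2\pi)^3}\,\sigma(p)^2e^{-|t|\om(p)+ipx}.
\]
As a tool we shall also replace space by the torus of side $L\in\mathbb N$. The covariance $D_L$ is then obtained by replacing the integral by $L^{-3}\sum_p$, with $p\in(2\pi/L)\mathbb Z^3$ and $|p|\le L$. For $L\le\infty$ and $0\le\kappa\le1$ of compact support, put
\[
\langle F\rangle_{L,\kappa}=\frac{\mathbb E\big(F\,e^{-g\int\kappa U(\xi)}\big)}{\mathbb E\big(e^{-g\int\kappa U(\xi)}\big)} .
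\]
For $L=\infty$ this is the Feynman--Kac representation of \eqref{eq:ham}. By $\kappa\to1$ we mean that $\kappa=1$ on balls around the origin whose radius tends to infinity. Connected correlation functions are written with semicolons.

\begin{proposition}\label{pr:cluster}
There are $g_0\in(0,1)$ and $c>0$ such that, for all polynomials $P_1,\dots,P_n$ and all $l\ge0$,
\begin{equation}\label{eq:cluster}
\big|\partial_g^l\langle P_1(\xi(z_1));\dots;P_n(\xi(z_n))\rangle_{L,\kappa}\big|\le Ce^{-c\diam\{z_1,\dots,z_n\}},
\end{equation}
uniformly in $L$, $\kappa$ and $g\in[0,g_0]$. The moments have limits $\langle\cdot\rangle_L$ as $\kappa\to1$. These are continuous and translation invariant, satisfy \eqref{eq:cluster}, and converge to the moments $\langle\cdot\rangle_\infty$ as $L\to\infty$.
\end{proposition}

This follows from a standard cluster expansion, which is given in Appendix \ref{ap:cluster}.

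Let $L<\infty$, and let $\mathfrak h_L$ be the space of real trigonometric polynomials with momenta $|p|\le L$. Consider on this finite dimensional Euclidean space the Schr\"odinger operator
\[
-\tfrac12\Delta+\mathcal U(\phi),\qquad \mathcal U(\phi)=\tfrac12\|\om\phi\|^2+g\int U(\rho\phi)\,dx .
\]
Its normalized ground state $e^{-\Phi}$ is a strictly positive Schwartz function. After subtraction of the ground state energy, the operator is unitarily equivalent to
\[
H=-\tfrac12\Delta+\nabla\Phi\cdot\nabla=\tfrac12\nabla^*\nabla\qquad\text{on}\quad\cH=L^2(e^{-2\Phi}d\phi),
\]
and $C_c^\infty$ is a core for $H$. By the Feynman--Kac formula $\langle\cdot\rangle_L$ is the expectation in the stationary Markov process generated by $H$, with $\xi=\rho\phi$. If $F$ is a polynomial in the fields at times $t\ge0$, let $[F]\in\cH$ be its conditional expectation given the field at time zero. Then
\begin{equation}\label{eq:OS}
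\big\langle[F'],e^{-tH}[F]\big\rangle=\big\langle\overline{\Theta F'}\,F_t\big\rangle_L ,
\end{equation}
where $\Theta$ is the time reflection and $F_t$ is the time translate of $F$.

For $L=\infty$ we take \eqref{eq:OS} as the definition of the Hilbert space $\cH$, generated by the vectors $[F]$, and of the Hamiltonian $H\ge0$. Indeed, positivity of the scalar product and symmetry and contractivity of the time shifts pass to the limit, and the semigroup is continuous because the moments are. Space translations act unitarily and commute with $H$. This is the vacuum representation of the theory without adiabatic cutoff. For all $L\le\infty$ we set
\[
\Omega=[1],\qquad T=e^{-H},\qquad \cH_E=\mathbf 1(H\le E)\,\cH .
\]

\section{Wick products and states of bounded energy}\label{se:wick}

From now on Wick products are taken with respect to the \emph{interacting} expectation, see e.g.\ \cite{LM}. They are generated by the formal series $\wick{e^X}=e^X/\langle e^X\rangle$. Expanding the logarithm of $\langle e^{X+Y}\rangle/\langle e^X\rangle\langle e^Y\rangle$ gives
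\begin{equation}\label{eq:diagram}
\big\langle\wick{X_1\cdots X_{n'}}\ \wick{Y_1\cdots Y_n}\big\rangle=\sum_\pi\prod_{B\in\pi}\langle B\rangle^{\rm c}.
\end{equation}
Here $\pi$ runs over the partitions of the $n'+n$ variables in which every block contains both an $X$ and a $Y$, and $\langle B\rangle^{\rm c}$ is the connected function of the block $B$. For an $n$-particle wave function $f$ define
\[
K_nf=\frac1{\sqrt{n!}}\int f(x_1,\dots,x_n)\,\big[\wick{\xi(0,x_1)\cdots\xi(0,x_n)}\big]\,dx,\qquad K_01=\Omega .
\]
Let $\cF^N$ be the space of at most $N$ particles, and let $K:\cF^N\to\cH$ act as $K_n$ on the $n$-particle sector.

\begin{proposition}\label{pr:K}
Let $N$ be fixed and $L\le\infty$.
\begin{itemize}
\item[a)] The operators $K^*T^jK$ are smooth in $g\in[0,g_0]$ in the operator norm. They and each of their derivatives are bounded uniformly in $j\ge0$ and $L$. At $g=0$ they equal $\Gamma(\sigma^2e^{-j\om})$.
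\item[b)] We have $\|TK-Ke^{-H_\om}\|=o(1)$, and $\|\chi(H)K-K\chi(H_\om)\|=o(1)$ for $\chi\in C_c(\R)$. The same holds for $\chi(H,\bP)$ with $\chi\in C_c(\R^4)$.
\end{itemize}
\end{proposition}

\begin{proof}
The kernel of $K_{n'}^*T^jK_n$ is $(n!\,n'!)^{-1/2}$ times \eqref{eq:diagram}, with $X_i=\xi(0,x_i')$ and $Y_i=\xi(j,x_i)$. Each block contains a point $x_i'$ and a point $x_k$. By \eqref{eq:cluster} the kernel and its $g$-derivatives are thus integrable in $x$ uniformly in $x'$, and vice versa. The Schur test gives a).

Put $B=TK-Ke^{-H_\om}$. Expanding $B^*B$ and using a), we find that it is smooth in $g$ and vanishes at $g=0$, so that $\|B\|\le Cg^{1/2}$. The statement on $\chi(H)$ follows by approximating $\chi(-\log y)$ uniformly on $[0,1]$ by polynomials. The last statement follows from the Stone--Weierstrass theorem, since $K$ intertwines space translations.
\end{proof}

The next proposition shows that no state of low energy is missed by $K$.

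\begin{proposition}\label{pr:number}
For every $E\ge0$ there are $N$ and $C$ such that, for small $g$ and all $L\le\infty$,
\begin{equation}\label{eq:number}
\|F\|\le C\|K^*F\|,\qquad F\in\cH_E .
\end{equation}
\end{proposition}

\begin{proof}
We begin with $L<\infty$. We shall show that the gradient $\nabla:\cH\to\cH\otimes\mathfrak h_L$ behaves like an annihilation operator.

\emph{Step 1: the gradient lowers the energy.} For small $g$ the function $\mathcal U_1=\mathcal U-\frac18\|\om\phi\|^2$ is convex, because $\rho\le1\le\om$ and $U''$ is bounded from below. By the argument of Brascamp and Lieb \cite{BL}, this implies $\Hess\Phi\ge\om/2$. In fact, the ratio of $e^{-\Phi}$ to the ground state of the oscillator of frequency $\om/2$ is the limit as $t\to\infty$ of multiples of
\[
\mathbb E\exp\Big(-\int_0^t\mathcal U_1(e^{-s\om/2}\phi+X_s)\,ds\Big),
\]
where the Gaussian process $X_s$ does not depend on $\phi$. These functions are log-concave by Pr\'ekopa's theorem.

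On $C_c^\infty$ we have $\nabla H=(H+\Hess\Phi)\nabla$, as in the Bakry--\'Emery calculus \cite{BE}. By closure we obtain, for all $F$ in the domain of $H$,
\begin{equation}\label{eq:bochner}
\|\nabla F\|^2=2\langle F,HF\rangle,\qquad \big\langle\nabla F,(H+\om/2)\nabla F\big\rangle\le2\|HF\|^2 ,
\end{equation}
where $H$ acts on the first tensor factor and $\om$ on the second. In particular $H\ge1/2$ on $\Omega^\perp$.

\emph{Step 2: its adjoint raises the degree.} Let $a=\rho/2\om$. We claim that for every $n$ and every $F$ in the domain of $H$
\begin{equation}\label{eq:raise}
\big\|(K_n^*\otimes a)\nabla F-\sqrt{n+1}\,K_{n+1}^*F\big\|\le Cg\|F\| .
\end{equation}
Write $\xi(x)=\xi(0,x)$ and $\tilde\xi(y)=2(a\nabla\Phi)(y)$. If $Y$ is linear in $\phi$ and $v\in\mathfrak h_L$, then
\[
\partial_v^*\,\wick{e^Y}=(2\partial_v\Phi-\partial_vY)\,\wick{e^Y}=\wick{(2\partial_v\Phi)\,e^Y},
\]
because $\langle2\partial_v\Phi\,\wick{e^Y}\rangle=\partial_vY$ by integration by parts. Hence $(K_n^*\otimes a)\nabla F$ is the function
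\begin{equation}\label{eq:ibp}
(x_1,\dots,x_n,y)\mapsto(n!)^{-1/2}\big\langle\wick{\xi(x_1)\cdots\xi(x_n)\tilde\xi(y)},F\big\rangle .
\end{equation}
Now $H\phi=\nabla\Phi$. Differentiating the eigenvalue equation of $e^{-\Phi}$ gives $H\nabla\Phi=\nabla\mathcal U$. Thus $(H+\om)(H-\om)\phi$ is the projection of $g\rho\,U'(\xi)$ onto $\mathfrak h_L$, and inverting $H+\om$ we get
\[
\tilde\xi(y)=\xi(y)+2g\int_0^\infty dt\int dy'\,D_L(t,y-y')\,\big[U'(\xi(t,y'))\big].
\]
Insert this in \eqref{eq:ibp}. The first term gives $\sqrt{n+1}\,K_{n+1}^*F$. The second term involves the vectors
\[
\big[\wick{\xi(0,x_1)\cdots\xi(0,x_n)\,U'(\xi(t,y'))}\big],
\]
since the conditional expectation commutes with Wick multiplication by time zero fields. Integration against these Wick products is a bounded map from $L^2(dx\,dy')$ to the $L^2$ space of the process, uniformly in $t$ and $L$, by \eqref{eq:diagram}, \eqref{eq:cluster} and the Schur test. The conditional expectation is a contraction, and convolution with $D_L(t,\cdot)$ has norm at most $e^{-t}$. This proves \eqref{eq:raise}.

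\emph{Step 3: induction on the energy.} For $E<1/2$ the claim holds with $N=0$. Let $E\ge1/2$, and suppose that it holds at energy $E-1/8$ with some $N$. As $K^*\Omega$ is the Fock vacuum, which is orthogonal to $K^*(\Omega^\perp)$, it suffices to consider $F\in\cH_E\cap\Omega^\perp$. By Step 1, $G=\nabla F$ satisfies
\[
\|F\|^2\le\|G\|^2\le2E\|F\|^2,\qquad\langle G,(H+\om/2)G\rangle\le E\|G\|^2 .
\]
By Chebyshev's inequality, the component of $G$ in the spectral subspace $\{H+\om/2\le E+1/4\}$ has squared norm at least $\|G\|^2/(4E+1)$. On this subspace $H\le E-1/4$ and $\om\le2E+1$, so that $a$ is bounded from below. Choose $\chi\in C_c(\R)$ equal to $1$ on $[0,E-1/4]$ and vanishing above $E-1/8$. The inductive hypothesis and Proposition \ref{pr:K} give
\[
\|F\|\le C\|(\chi(H)\otimes a)G\|\le C\|(K^*\chi(H)\otimes a)G\|\le C\|(K^*\otimes a)G\|+o(1)\|F\| .
\]
By \eqref{eq:raise} we obtain \eqref{eq:number} with $N+1$ in place of $N$, for small $g$. Every $E$ is reached in finitely many steps.

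\emph{Step 4: infinite volume.} Choose $\chi\in C_c(\R)$ equal to $1$ on $[0,E]$ and vanishing above $E+1$. The result at energy $E+1$ and Proposition \ref{pr:K} give, for small $g$ and $L<\infty$,
\begin{equation}\label{eq:limit}
\|\chi(H)F\|\le C\|K^*F\|+\tfrac12\|F\|,\qquad F\in\cH .
\end{equation}
Take $F=[F_0]$ with a fixed polynomial $F_0$, and let $L\to\infty$. The numbers $\langle F,T^jF\rangle$ converge, hence so do $\|F\|$ and $\|\chi(H)F\|$. The functions $K_n^*F$ converge pointwise. Their expansion in connected functions has no block made only of fields $\xi(0,x_i)$. They are therefore bounded by $C\prod_ie^{-c|x_i|}$ for $x_i\in[-L/2,L/2]^3$, and $\|K^*F\|$ converges too. So \eqref{eq:limit} holds for $L=\infty$ on a dense set, and thus on $\cH$. For $F\in\cH_E$ it gives \eqref{eq:number}.
\end{proof}

\section{Clustering at real time and one-particle states}\label{se:one}

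In the rest of the main text $L=\infty$. We fix $E\ge1$, put $E_j=E+j$, and fix $N\ge2E_{10}$ so large that \eqref{eq:number} holds on $\cH_{E_{10}}$.

On the $n$-particle sector let $d(x)=\min_{i<j}|x_i-x_j|$, with $d=\infty$ if $n\le1$. Let $1_r$ be the projection onto $\{d\ge r\}$. For an operator $Y$ defined on $\cF^N$, and an operator $A$ from $\cF^N$ to itself, we set
\[
\|Y\|_k=\sup_{r\ge0}\,(1+r)^k\|Y1_r\|,\qquad |A|_k=\sup_{r\ge0}\,(1+r)^k\|1_rA1_r\| .
\]
Clearly
\begin{equation}\label{eq:ideal}
\|Y\|\le\|Y\|_k,\qquad\|XY\|_k\le\|X\|\,\|Y\|_k,\qquad\|Y\|_k^2=|Y^*Y|_{2k}.
\end{equation}
If $M$ acts on each sector as the convolution with a symmetric measure $M^{(n)}$, we put $[M]_k=\max_n\int(1+|y|)^k|M^{(n)}|(dy)$. A translation by $y\in\R^{3n}$ changes $d$ by at most $2|y|$. Extending the operators by zero on the complement of the symmetric functions, we deduce
\begin{equation}\label{eq:mult}
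\|YM\|_k\le C[M]_k\|Y\|_k,\qquad|M'^*AM|_k\le C[M']_k[M]_k|A|_k .
\end{equation}

To pass from imaginary to real time we use polynomial approximation in $T$, cf.\ \cite{BF}.

\begin{proposition}\label{pr:cheb}
Let $\Lambda$ be a linear map from $C[0,1]$ to a Banach space, with $\|\Lambda\|\le1$. Suppose that $\|\Lambda(y^j)\|\le e^{-\alpha}$ for all $j\ge0$, where $\alpha\ge0$. Then $\|\Lambda(\psi)\|\le C_k(1+\alpha)^{-k}\|\psi\|_{C^{k+1}}$ for all $k\ge1$.
\end{proposition}

\begin{proof}
Expand $\psi=\sum_j\psi_j\,t_j$ in the Chebyshev polynomials $t_j$ of the interval $[0,1]$. Then $|\psi_j|\le C_k(1+j)^{-k-1}\|\psi\|_{C^{k+1}}$. We have $|t_j|\le1$, and the moduli of the coefficients of $t_j$ add up to at most $6^j$. Hence $\|\Lambda(t_j)\|\le e^{-\alpha/2}$ for $j\le\alpha/4$, and $\|\Lambda(t_j)\|\le1$ for the other $j$. Summing gives the claim.
\end{proof}

We compare the theory with one in which the $n$ fields in $K_n$ belong to independent copies. Let $\tilde K=\Gamma(K_1)$, which maps $\cF^N$ into the symmetric Fock space over $\cH$, and let $\tilde H=d\Gamma(H)$. Put
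\[
R(\chi)=K^*\chi(H)K-\tilde K^*\chi(\tilde H)\tilde K .
\]

\begin{proposition}\label{pr:real}
For smooth $\chi$ supported in a fixed compact set, and every $k$,
\[
|R(\chi)|_k\le o(1)\,\|\chi\|_{C^{k+2}} .
\]
Moreover $K_1^*\chi(H)K_1$ is a Fourier multiplier with a smooth symbol. As $g\to0$ this symbol converges to $\sigma^2\chi(\om)$ uniformly, with all derivatives.
\end{proposition}

\begin{proof}
Consider first $\chi(s)=e^{-js}$. The partitions into pairs in \eqref{eq:diagram} add up to $\Gamma(K_1^*T^jK_1)=\tilde K^*e^{-j\tilde H}\tilde K$. Any other partition has a block with at least three elements. The connected function of this block vanishes at $g=0$, so it is bounded by $Cg\,e^{-c\diam}$. Two of its points lie on the same side, and between two projections $1_r$ their distance is at least $r$. By the Schur test $\|1_rR(\chi)1_r\|\le Cg\,e^{-cr/2}$, uniformly in $j$.

For general $\chi$ we have $\|R(\chi)\|\le C\sup|\chi|$. Proposition \ref{pr:cheb}, applied to $\psi(y)=\chi(-\log y)$ with $\alpha=cr/2+|\log g|$, yields
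\[
\|1_rR(\chi)1_r\|\le C(1+r+|\log g|)^{-k-1}\|\chi\|_{C^{k+2}},
\]
which proves the first claim. The convolution kernel of $K_1^*\chi(H)K_1$ is $\langle[\wick{\xi(0,x)}],\chi(H)[\wick{\xi(0,0)}]\rangle$. Its difference from the value at $g=0$ is bounded by $C\sup|\chi|$ in general, and by $Cg\,e^{-c|x|}$ for $\chi(s)=e^{-js}$. For smooth $\chi$ the difference is therefore $O((1+|x|+|\log g|)^{-k})$ for every $k$. The second claim follows by Fourier transformation.
\end{proof}

We can now construct the particle. Let $\mathcal B=\{p:\om(p)\le E_7\}$, and fix $\delta\in(0,1/4)$ such that $\sqrt{4+|p|^2}\ge\om(p)+4\delta$ on $\mathcal B$.

\begin{proposition}\label{pr:particle}
For small $g$ there are smooth positive functions $\ve$ and $Z$ on $\R^3$, and an isometry $\iota:L^2(\{\om\le E_6\})\to\cH$, with the following properties.
\begin{itemize}
\item[a)] $\ve-\om$ and $Z-\sigma^2$ are supported in $\mathcal B$, and tend to zero with all derivatives as $g\to0$.
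\item[b)] $H\iota=\iota\ve$ and $\bP\iota=\iota p$.
\item[c)] $K_1Z^{-1/2}-\iota$ maps $L^2(\{\om\le E_6\})$ into the spectral subspace $\{H-\ve(\bP)\ge2\delta\}$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $\cH^{(1)}$ be the part of $\Omega^\perp$ where $\bP\in\mathcal B$ and $H\le\om(\bP)+3\delta$. This compact region does not meet the spectrum of $(H_\om,\bP)$ in the sectors $n\ge2$. By Proposition \ref{pr:K}, $\|K_n^*F\|\le o(1)\|F\|$ for $F\in\cH^{(1)}$ and $n\ge2$. Also $K_0^*F=0$, so \eqref{eq:number} gives
\begin{equation}\label{eq:K1}
\|F\|\le C\|K_1^*F\|,\qquad F\in\cH^{(1)} .
\end{equation}
The isometry in the polar decomposition of $K_1^*|_{\cH^{(1)}}$ intertwines translations. Its range is thus $L^2(\mathcal B')$ for a measurable set $\mathcal B'\subset\mathcal B$. Let $\iota$ be its inverse. The operators $\iota^*H\iota$ and $K_1^*\iota\ge0$ commute with translations, so they are the multiplications by functions $\ve$ and $Z^{1/2}$ on $\mathcal B'$. Setting $Z=0$ on $\mathcal B\setminus\mathcal B'$, the component of $K_1f$ in $\cH^{(1)}$ is $\iota Z^{1/2}f$ for $f\in L^2(\mathcal B)$. The remaining component lies in $\{H>\om(\bP)+3\delta\}$.

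Apply \eqref{eq:K1} to $(T-e^{-\om(\bP)})F$ and use Proposition \ref{pr:K}. This gives $\ve-\om=o(1)$ in $L^\infty(\mathcal B')$. Cover $\mathcal B$ by finitely many shells $\{|\om-e_i|<\delta/2\}$ with $1\le e_i\le E_7$. Choose smooth functions $\chi_i$, equal to $1$ on $[0,e_i+\delta]$ and supported in $[-1,e_i+2\delta]$. Almost everywhere on the part of $\mathcal B$ in the $i$-th shell we then have, as symbols,
\begin{equation}\label{eq:Z}
Z=K_1^*\chi_i(H)K_1,\qquad Z\ve=K_1^*H\chi_i(H)K_1 .
\end{equation}
By Proposition \ref{pr:real} these functions are smooth, and they converge to $\sigma^2$ and $\sigma^2\om$ with all derivatives. In particular $Z>0$ and $\mathcal B'=\mathcal B$ up to a null set. Finally we use a fixed partition of unity to join $\ve$ to $\om$ and $Z$ to $\sigma^2$ in the region $E_6<\om<E_7$, and we restrict $\iota$.
\end{proof}

For $\om(p)\le E_6$, the numbers $\ve(p)$ and $Z(p)$ are thus the position and the weight of the isolated lowest atom in the spectral measure of the connected two-point function. The asymptotic Hamiltonian and the space of asymptotic configurations are
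\[
H_\ve=d\Gamma(\ve),\qquad\cF_E=\mathbf 1(H_\ve\le E)\,\cF\subset\cF^N .
\]
Since $\|H_\ve-H_\om\|=o(1)$ on $\cF^N$, Proposition \ref{pr:K} b) also holds with $H_\ve$ in place of $H_\om$.

\section{Asymptotic completeness}\label{se:ac}

We first remove from each field in $K_n$ the part which does not create a single particle. As in Haag--Ruelle theory, this is done by an average in time. Choose $u\in C_c^\infty((-1,E_5))$ with $0\le u\le1$ and $u=1$ on $[0,E_4]$. Choose a Schwartz function $\gamma$ such that $\beta(e)=\int\gamma(s)e^{ise}ds$ is supported in $(-\delta,\delta)$ and $\beta(0)=1$. Define
\begin{equation}\label{eq:I}
M_s=\Gamma(Z^{-1/2})\,u(H_\ve)\,e^{-isH_\ve},\qquad I=\int\gamma(s)\,e^{isH}KM_s\,ds .
\end{equation}
The operator $I:\cF^N\to\cH$ changes the energy by at most $\delta$, so its range lies in $\cH_{E_6}$.

\begin{proposition}\label{pr:I}
We have $\|I-KM_0\|=o(1)$. For every real smooth function $\chi$ and every $k$,
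\begin{equation}\label{eq:Iest}
\big|I^*\chi(H)I-(u^2\chi)(H_\ve)\big|_k=o(1),\qquad\big\|\chi(H)I-I\chi(H_\ve)\big\|_k=o(1).
\end{equation}
\end{proposition}

\begin{proof}
Let $\zeta\in C_c^\infty((-1,E_7))$ be equal to $1$ on $[0,E_6]$, so that $I=\zeta(H)I=I\zeta(H_\ve)$. By Proposition \ref{pr:K}, $\zeta(H)e^{isH}KM_s-KM_0$ tends to zero in norm for each $s$. Dominated convergence gives the first claim.

In \eqref{eq:Iest} we may assume that $\chi$ has compact support. Replace $K,H$ by $\tilde K,\tilde H$ in \eqref{eq:I}. The result is
\[
\tilde I=\beta\big(d\Gamma(H-\ve(\bP))\big)\,\Gamma(K_1Z^{-1/2})\,u(H_\ve)=\Gamma(\iota)\,u(H_\ve).
\]
For the last equality, decompose each factor $K_1Z^{-1/2}$ as in Proposition \ref{pr:particle} c). A term with at least one factor different from $\iota$ lies in $\{d\Gamma(H-\ve(\bP))\ge2\delta\}$, where $\beta$ vanishes. Consequently $\tilde I^*\chi(\tilde H)\tilde I=(u^2\chi)(H_\ve)$, and
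\[
I^*\chi(H)I-(u^2\chi)(H_\ve)=\iint\overline{\gamma(s')}\gamma(s)\,M_{s'}^*\,R\big(\chi\,e^{i(s-s')\,\cdot}\big)\,M_s\,ds\,ds' .
\]
The symbols of $M_s$ are smooth and supported in a fixed compact set. So $[M_s]_k$ grows at most polynomially in $s$, uniformly in $g$. Proposition \ref{pr:real} and \eqref{eq:mult} now give the first estimate in \eqref{eq:Iest}.

For the second, put $Y=\chi(H)I-I\chi(H_\ve)$ and expand $Y^*Y$ in four terms. Apply the first estimate to the functions $\chi^2$, $\chi$ and $1$. The main terms cancel, so $|Y^*Y|_{2k}=o(1)$ by \eqref{eq:mult}. We conclude by \eqref{eq:ideal}.
\end{proof}

Next we correct $I$ to an isometry. To compensate for the cutoff $u$ we add an auxiliary space on which the energy is high. Let $b$ be a smooth nondecreasing function with $b(s)=s$ for $s\le E_3$, and equal to a constant $b_\infty$ for $s\ge E_4$. Put
\[
\hat\cH=\cH\oplus\cF^N,\qquad\hat H=b(H)\oplus b_\infty,\qquad\hat If=If\oplus(1-u^2)^{1/2}(H_\ve)f .
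\]
Since $b=b_\infty$ at all nonnegative points where $u\ne1$, Proposition \ref{pr:I} gives
\begin{equation}\label{eq:hat}
|\hat I^*\hat I-1|_5=o(1),\qquad\|\hat H\hat I-\hat I\,b(H_\ve)\|_5=o(1).
\end{equation}
The usual normalization $\hat I(\hat I^*\hat I)^{-1/2}$ need not preserve the second estimate, because it mixes separated configurations with close ones. We use instead a triangular factorization, of Cholesky type, with respect to the scale of $d$. Let
\[
r_j=2^j-1,\qquad q_j=1_{r_j}-1_{r_{j+1}},\qquad j\ge0 .
\]

\begin{proposition}\label{pr:iso}
For small $g$ there is an operator $Y'$ on $\cF^N$, with $\|Y'\|_5=o(1)$, such that $\cI=\hat I(1+Y')$ is an isometry. The operator
\[
V=\hat H\cI-\cI\,b(H_\ve)
\]
satisfies $\|V\|_5=o(1)$.
\end{proposition}

\begin{proof}
Let $A=\hat I^*\hat I-1$ and $X_j=(1_{r_{j+1}}+\frac12q_j)Aq_j$. Then
\[
X_j+X_j^*=1_{r_j}A1_{r_j}-1_{r_{j+1}}A1_{r_{j+1}},\qquad\|X_j\|\le2^{-5j}|A|_5 ,
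\]
and $X_j1_r=0$ for $r\ge r_{j+1}$. Hence $X=\sum_jX_j$ satisfies $X+X^*=A$ and $\|X\|_5\le C|A|_5=o(1)$.

The operators with finite norm $\|\cdot\|_5$ form a Banach space. By \eqref{eq:ideal}, for small $g$ the map $Y\mapsto X-\frac12Y^*Y$ is a contraction of the ball of radius $2\|X\|_5$ in this space. Its fixed point satisfies
\[
(1+Y)^*(1+Y)=1+X+X^*=\hat I^*\hat I .
\]
Thus $\cI=\hat I(1+Y)^{-1}$ is an isometry, and $Y'=-(1+Y)^{-1}Y$ has $\|Y'\|_5=o(1)$. Finally
\[
V=\big(\hat H\hat I-\hat I\,b(H_\ve)\big)+\hat H\hat IY'-\hat IY'b(H_\ve).
\]
Each term is $o(1)$ in the norm $\|\cdot\|_5$, by \eqref{eq:hat}, \eqref{eq:ideal} and \eqref{eq:mult}. For the last one, note that the symbol of $b(H_\ve)-b_\infty$ is smooth with compact support.
\end{proof}

Let $\Pi=1-\cI\cI^*$, and let $\bar H=\Pi\hat H\Pi$, regarded as an operator on the range of $\Pi$.

\begin{proposition}\label{pr:gap}
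For small $g$ we have $\bar H\ge E_1$.
\end{proposition}

\begin{proof}
Suppose that $e\le E_1$ is in the spectrum of $\bar H$. Since $\cI^*\hat H\Pi=V^*\Pi$, there is a unit vector $F=\Pi F$ with $\|(\hat H-e)F\|=o(1)$. Let $F'$ be its component in the spectral subspace $\{\hat H\le E_2\}=\cH_{E_2}\oplus0$. Then $\|F-F'\|=o(1)$.

As $\hat I^*F=0$, we have $\|I^*F'\|=o(1)$. Proposition \ref{pr:I} and the boundedness of $Z$ then give $\|u(H_\ve)K^*F'\|=o(1)$. By Proposition \ref{pr:K},
\[
\|K^*F'\|=\|K^*u(H)F'\|=o(1).
\]
For small $g$ this contradicts \eqref{eq:number}.
\end{proof}

The dimension of space enters through the following estimate, proved in Appendix \ref{ap:free}. Let $w=(1+d)^{-2}$, which vanishes on the sectors $n\le1$.

\begin{proposition}\label{pr:free}
For small $g$ we have $\|w(b(H_\ve)-z)^{-1}w\|\le C$, uniformly for $\operatorname{Re}z\le E+1/2$ and $\operatorname{Im}z\ne0$.
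\end{proposition}

We shall use the theorem of Kato and Lavine in the following form \cite[Thms.~XIII.30, XIII.31]{RS}. Let $A_0$, $\mathsf w$ and $A=A_0+\mathsf wB\mathsf w$ be bounded self-adjoint operators, with $B$ bounded, and let $O$ be a bounded open interval. Suppose that $\mathsf w(A_0-z)^{-1}\mathsf w$ and $\mathsf w(A-z)^{-1}\mathsf w$ are uniformly bounded for $\operatorname{Re}z\in O$, $\operatorname{Im}z\ne0$. Then, for $f$ in the range of $\mathbf 1_O(A_0)$, the function $\|\mathsf we^{-itA_0}f\|$ is square integrable and $e^{itA}e^{-itA_0}f$ has limits as $t\to\pm\infty$. The limits define unitary maps onto the range of $\mathbf 1_O(A)$, which intertwine $A_0$ and $A$.

We now come to the main result.

\begin{theorem}\label{th:main}
Let $\la>0$ and let $P$ be a real polynomial bounded from below. For every $E\ge1$ there is $g_E>0$ such that the following holds for $0\le g\le g_E$. For all $f\in\cF_E$ the limits
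\begin{equation}\label{eq:wave}
W_\pm f=\lim_{\tau\to\pm\infty}\frac1\tau\int_0^\tau e^{itH}K\,\Gamma(Z^{-1/2})\,e^{-itH_\ve}f\,dt=\lim_{t\to\pm\infty}e^{itH}Ie^{-itH_\ve}f
\end{equation}
exist in norm. The wave operators $W_\pm$ are isometric, intertwine $(H_\ve,\bP)$ with $(H,\bP)$, and are complete:
\[
W_+\cF_E=W_-\cF_E=\cH_E .
\]
In particular $S=W_+^*W_-$ is a unitary operator on $\cF_E$ which conserves energy and momentum.
\end{theorem}

\begin{proof}
Put
\[
\hat H_0=\cI\,b(H_\ve)\,\cI^*+\Pi\hat H\Pi,\qquad\mathsf w=\cI w\cI^*+\Pi,\qquad A=\cI^*V=\cI^*\hat H\cI-b(H_\ve).
\]
Then
\begin{equation}\label{eq:blocks}
\hat H-\hat H_0=\cI A\cI^*+\Pi V\cI^*+\cI V^*\Pi .
\end{equation}
By Proposition \ref{pr:iso}, $V$ vanishes on the sectors $n\le1$ and $\|Vq_j\|\le o(1)2^{-5j}$. The same is true of $A$. \emph{Since $A$ is self-adjoint}, it follows that
\[
\|q_iAq_j\|\le o(1)\,2^{-5\max(i,j)} .
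\]
On the other hand $\|q_jf\|\le4^{j+1}\|wf\|$. Summing over $i$ and $j$ we obtain
\[
\|Vf\|\le o(1)\|wf\|,\qquad|\langle f',Af\rangle|\le o(1)\|wf'\|\,\|wf\| .
\]
By \eqref{eq:blocks} we can therefore write $\hat H-\hat H_0=\mathsf wB\mathsf w$ with $\|B\|=o(1)$.

By Propositions \ref{pr:gap} and \ref{pr:free}, $G_0(z)=\mathsf w(\hat H_0-z)^{-1}\mathsf w$ is bounded for nonreal $z$ with $\operatorname{Re}z\le E+1/2$, uniformly in $z$ and $g$. For small $g$ the same then holds for
\[
\mathsf w(\hat H-z)^{-1}\mathsf w=(1+G_0(z)B)^{-1}G_0(z).
\]
The theorem of Kato and Lavine applies with $O=(-1,E+1/2)$. The spectral subspace of $\hat H_0$ for $[0,E]$ is $\cI\cF_E$, by Proposition \ref{pr:gap}, and that of $\hat H$ is $\cH_E\oplus0$. Writing $f_t=e^{-itH_\ve}f$, we obtain unitary maps $W_\pm:\cF_E\to\cH_E$ such that $HW_\pm=W_\pm H_\ve$ and
\[
\|\cI f_t-e^{-itH}W_\pm f\|\to0\qquad(t\to\pm\infty).
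\]

It remains to identify these maps with \eqref{eq:wave}. The function $\|wf_t\|$ is square integrable and uniformly continuous, so it tends to zero. The dyadic decomposition gives $\|Y'f_t\|\le C\|wf_t\|$, and $\hat If_t=If_t\oplus0$. This proves the second formula in \eqref{eq:wave}. Finally, $e^{itH}If_t=\int\gamma(s)\Psi(t+s)\,ds$, where $\Psi(t)=e^{itH}K\Gamma(Z^{-1/2})f_t$ is bounded. As $\int\gamma=1$, the means of $e^{itH}If_t$ and of $\Psi(t)$ between $0$ and $\tau$ differ by $O(1/|\tau|)$. This proves the first formula, which also shows that $W_\pm$ intertwine the momenta.
\end{proof}

The first expression in \eqref{eq:wave} contains none of the auxiliary choices. It is the time average of Wick products of the interacting field, smeared with freely moving wave packets and applied to the vacuum. The theorem shows in particular that there are no bound states of energy at most $E$, and that the spectrum of $H$ in $(0,E]$ is absolutely continuous.

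\section{Perturbative analysis of the $S$ matrix}\label{se:pert}

We now relate $S$ to perturbation theory and show that it is not trivial. The first step is to transfer the smoothness in $g$ from imaginary to real time. Let $\cK=\mathbf 1(H_\om\le E_{10})\cF$, a subspace of $\cF^N$ which does not depend on $g$. Let $K_\cK$ be the restriction of $K$ to it.

\begin{proposition}\label{pr:smooth}
There is $g_1>0$ such that, for every smooth $\chi$ supported in $[-1,E_8]$, the operator $K_\cK^*\chi(H)K_\cK$ is a smooth function of $g\in[0,g_1]$, and
\[
\big\|\partial_g^l\big(K_\cK^*\chi(H)K_\cK\big)\big\|\le C_l\|\chi\|_{C^{l+2}},\qquad l\ge0 .
\]
In particular $\ve$ and $Z$ are smooth in $g$, with values in $L^\infty(\mathcal B)$.
\end{proposition}

\begin{proof}
By Proposition \ref{pr:K}, $K_\cK^*K_\cK=\Gamma(\sigma^2)+O(g)$ is smooth in $g$, and invertible for small $g$. So $J=K_\cK(K_\cK^*K_\cK)^{-1/2}$ is an isometry, and each $g$-derivative of $J^*T^jJ$ is bounded uniformly in $j$. It suffices to prove the claim with $J$ in place of $K_\cK$.

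Let $\Pi'=1-JJ^*$. Choose $\chi_0\in C_c(\R)$ equal to $1$ on $[0,E_9]$ and vanishing above $E_{10}$. If $F=\Pi'F$, then $\chi_0(H_\om)K^*F=0$. Propositions \ref{pr:K} and \ref{pr:number} give $\|\chi_0(H)F\|\le o(1)\|F\|$. Therefore $\|\Pi'T\Pi'\|\le\varrho:=e^{-E_8-1/2}$ for $g\le g_1$. The Feshbach formula reads
\begin{equation}\label{eq:feshbach}
J^*(z-T)^{-1}J=\Big(z-\sum_{j\ge1}z^{1-j}\Sigma_j\Big)^{-1},\qquad\Sigma_j=J^*T(\Pi'T)^{j-1}J ,
\end{equation}
for nonreal $z$ with $|z|>\varrho$, and $\|\Sigma_j\|\le C\varrho^j$.

Expanding $\Pi'$, we write $\Sigma_j$ as a signed sum of $2^{j-1}$ products of at most $j$ contractions $J^*T^iJ$. Hence $\|\partial_g^l\Sigma_j\|\le C_l3^j$ for all $l$. We combine the two bounds by the interpolation inequality
\begin{equation}\label{eq:interp}
\|h\|_{C^l}\le C\|h\|_{C^0}^{1-l/l'}\|h\|_{C^{l'}}^{l/l'},\qquad l<l',
\end{equation}
on $[0,g_1]$. Taking $l'$ large we get $\|\partial_g^l\Sigma_j\|\le C_{l,\varrho'}\varrho'^j$ for every $\varrho'>\varrho$. The series in \eqref{eq:feshbach} is thus smooth in $g$ and analytic in $|z|>\varrho$.

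The left side of \eqref{eq:feshbach} has norm at most $|\operatorname{Im}z|^{-1}$. Differentiating the inverse, we see that its $l$-th derivative is $O(|\operatorname{Im}z|^{-l-1})$ on bounded subsets of $\{|z|\ge e^{-E_8}\}$. The function $\psi(y)=\chi(-\log y)$ has an almost analytic extension $\tilde\psi$ supported in such a set, with $|\bar\partial\tilde\psi|\le C\|\chi\|_{C^{l+2}}|\operatorname{Im}z|^{l+1}$. The Helffer--Sj\"ostrand formula $\psi(T)=\pi^{-1}\int\bar\partial\tilde\psi(z)(T-z)^{-1}d^2z$ gives the estimate. The last statement follows from \eqref{eq:Z}.
\end{proof}

The proof also determines the Taylor coefficients at $g=0$. Those of $K^*T^jK$ are the Euclidean Feynman amplitudes with propagator $D_\infty$. They give the coefficients of the resolvent for $|z|>1$ by the Neumann series. Those of $K_\cK^*\chi(H)K_\cK$ follow by analytic continuation in $z$ and the Helffer--Sj\"ostrand formula.

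We call an $n$-particle wave function $f$ \emph{separated} if $\hat f$ is smooth and has compact support in the set where $\sum_i\om(p_i)<E$ and the $p_i$ are distinct. For small $g$ it belongs to $\cF_E$. For separated $f,f'$ with $n,n'$ particles, consider the finite time amplitude
\begin{align}
s_\tau(g)&=\big\langle e^{i\tau H}If'_\tau,\,e^{-i\tau H}If_{-\tau}\big\rangle\notag\\
&=\iint\overline{\gamma(t'-\tau)}\,\gamma(t+\tau)\,\big\langle M_{t'}f',K^*\zeta(H)e^{-i(t'-t)H}K\,M_tf\big\rangle\,dt\,dt' ,\label{eq:stau}
\end{align}
with $\zeta$ as in the proof of Proposition \ref{pr:I}. Put $e=\sum_i\om(p_i)$, $e'=\sum_j\om(p_j')$ and
\[
\mathcal V(p',p)=c_{n+n'}\frac{(n+n')!}{\sqrt{n!\,n'!}}\,(2\pi)^{3-\frac32(n+n')}\,\delta\Big(\sum_jp_j'-\sum_ip_i\Big)\prod_j\sigma(p_j')\prod_i\sigma(p_i).
\]
This is the connected kernel of the interaction in \eqref{eq:ham} for $\kappa=1$, the Fourier transform being unitary.

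\begin{theorem}\label{th:pert}
Let $f,f'$ be separated. On some interval $[0,g_2]$ the function $g\mapsto\langle f',Sf\rangle$ is smooth, and $s_\tau$ converges to it with all derivatives as $\tau\to\infty$. Thus each perturbative order of $s_\tau$ has a limit, and these limits form the asymptotic expansion of $\langle f',Sf\rangle$.

If moreover $n,n'\ge2$, and $p_i\ne p_j'$ for all $i,j$ on the product of the supports of $\hat f$ and $\hat f'$, then
\begin{equation}\label{eq:born}
\langle f',Sf\rangle=-2\pi ig\int\overline{\hat f'(p')}\,\mathcal V(p',p)\,\delta(e'-e)\,\hat f(p)\,dp\,dp'+O(g^2).
\end{equation}
\end{theorem}

\begin{proof}
On the support of $\hat f$ the velocities $\nabla\ve(p_i)$ stay apart, uniformly for small $g$. By nonstationary phase there is $c>0$ such that $\|(1-1_{c|t|})f_t\|\le C_k|t|^{-k}$ for all $k$. Proposition \ref{pr:I} then gives $\|(HI-IH_\ve)f_t\|\le C_k|t|^{-k}$, and likewise for $f'$. Integrating in time we find
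\[
|s_\tau(g)-\langle f',Sf\rangle|\le C_k\tau^{-k},\qquad\tau\ge1,
\]
for all $k$, uniformly in $g$. On the other hand, by \eqref{eq:stau} and Proposition \ref{pr:smooth}, each $g$-derivative of $s_\tau$ grows at most polynomially in $\tau$. By \eqref{eq:interp} we get $\|s_\tau-s_{\tau'}\|_{C^l}\le C_l/\tau$ for $\tau\le\tau'\le2\tau$ and every $l$. Summing over dyadic intervals proves the first statement.

To prove \eqref{eq:born} we compute $s_\tau$ to first order. At $g=0$ the operator $K^*\chi(H)K$ is a Fourier multiplier. By the hypothesis on the supports, $s_\tau(0)=0$ and the derivatives of $M_t,M_{t'}$ do not contribute to $\partial_gs_\tau(0)$. For the same reason partitions containing a pair do not contribute, so at first order only the partition with a single block remains. The $g$-derivative of its connected function at $g=0$ is
\[
-c_{n+n'}(n+n')!\int dz\prod_iD_\infty(z-z_i).
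\]
Integrate over the time of the vertex $z$. For $\chi(s)=e^{-js}$ we find that $\partial_g(K^*\chi(H)K)|_{g=0}$ has, on the supports considered, the kernel
\[
\prod_k\sigma(p_k')\prod_i\sigma(p_i)\ \mathcal V(p',p)\left(\frac{\chi(e')-\chi(e)}{e'-e}-\frac{\chi(e')+\chi(e)}{e'+e}\right).
\]
By the remark after Proposition \ref{pr:smooth}, this formula extends to $\chi(s)=\zeta(s)e^{-i(t'-t)s}$. The products of $\sigma$'s in front cancel against $\Gamma(Z^{-1/2})$. The derivative at $g=0$ of the scalar product in \eqref{eq:stau} is therefore
\[
\int\overline{\hat f'}\,\mathcal V\hat f\left(-i\int_t^{t'}e^{iy(e'-e)}dy-\frac{e^{it(e'-e)}+e^{it'(e'-e)}}{e'+e}\right)dp\,dp' .
\]
Since $\nabla\om(p_1)\ne\nabla\om(p_2)$, the phase $e'-e$ has no critical point on the support of the integrand inside $\{\sum p_j'=\sum p_i\}$. The momentum integrals thus decrease rapidly in $y$, $t$ and $t'$. Letting $\tau\to\infty$ in \eqref{eq:stau} gives \eqref{eq:born}.
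\end{proof}

\begin{corollary}
Suppose that $c_j\ne0$ for some $j\ge4$, and let $E>j-2$. For all small $g>0$, $S-1$ has a nonzero matrix element between a state of two particles and a state of $j-2$ particles. In particular the $\varphi^4$ theory scatters, and the theories $\varphi^6,\varphi^8,\dots$ produce particles.
\end{corollary}

\begin{proof}
Choose distinct momenta $p_1',\dots,p_{j-2}'$ with sum zero, so small that $e'<E$. Then $e'>2$, and we can choose $p_1=-p_2\ne0$ with $2\om(p_1)=e'$, both different from all the $p_k'$. Let $\hat f,\hat f'$ be nonnegative, positive at these configurations, and supported near them and their permutations. The integral in \eqref{eq:born} is then a positive multiple of $c_j$, while $\langle f',f\rangle=0$.
\end{proof}

\section{Outlook}

At weak coupling the nonlocal interaction of \cite{DMP} has a complete particle interpretation in any prescribed range of energies. Whether a single value of the coupling works for all energies remains open. Our constants depend on the number of particles, and sufficiently many bosons in one Planck volume interact strongly however small $g$ is. A smallness argument like the one used here is therefore unlikely to settle the question.

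The theorem provides the quantities in terms of which the finite renormalization proposed in \cite{DMP} can be formulated, namely the exact dispersion relation $\ve$ and the exact amplitudes. Our estimates are not uniform as $\la\to0$, and say nothing about that limit.

The theory singles out the frame in which the localization is optimal. Its $S$ matrix reflects this already at first order, through the factors $\rho$ in \eqref{eq:born}. The existence of a Lorentz covariant interaction on QST is not addressed by these results.

\appendix

\section{Bounds for the connected correlation functions}\label{ap:cluster}

We prove Proposition \ref{pr:cluster} by the usual single scale cluster expansion, see \cite{Ri}. By \cite[Prop.~B.1]{DMP}, $|D_\infty(t,x)|\le Ce^{-(|t|+|x|)/2}$. The covariance $D_L$ differs from the periodization of $D_\infty$ by $O(e^{-\la^2L^2-|t|})$. Hence $|D_L(z)|\le Ce^{-3c_0|z|}$ uniformly in $L$, with $c_0=1/12$, distances being measured on the torus.

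Tile spacetime by unit cubes $Q$. For complex numbers $a_i$ with $g+\sum_i|a_i|\le\eta\le1$, put
\[
F_Q=\exp\Big(-g\int_Q\kappa\,U(\xi)+\sum_{z_i\in Q}a_i\xi(z_i)\Big).
\]
We keep only the finitely many cubes with $F_Q\ne1$. The connected function of $\xi(z_1),\dots,\xi(z_n)$ is $\partial_{a_1}\cdots\partial_{a_n}\log\mathbb E\prod_QF_Q$ at $a=0$. The forest formula \cite{BK,AR} writes $\mathbb E\prod_QF_Q$ as a sum of products $\prod_Y\mathsf k(Y)$ over the partitions of the cubes into sets $Y$. Here $\mathsf k(\{Q\})=\mathbb EF_Q=1+O(\eta)$, and for $|Y|\ge2$
\[
\mathsf k(Y)=\sum_{\mathcal T}\int_{[0,1]^{\mathcal T}}ds\ \mathbb E_{\mathcal T,s}\prod_{\{Q,Q'\}\in\mathcal T}\Big(\int_Qdz\int_{Q'}dz'\,D_L(z-z')\frac{\delta^2}{\delta\xi(z)\delta\xi(z')}\Big)\prod_{Q\in Y}F_Q .
\]
The sum is over the trees on $Y$, and $\mathbb E_{\mathcal T,s}$ is a centred Gaussian expectation whose covariance is bounded in modulus by $|D_L|$.

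Let $\nu=\deg U$. Each functional derivative of the exponent of $F_Q$ is a measure of total variation at most $C\eta\int_Q(1+|\xi|)^\nu$. Moreover $|F_Q|\le C\exp\sum_{z_i\in Q}|a_i||\xi(z_i)|$, because $U$ is bounded from below. We use the chain rule, Jensen's inequality and the bound $y^m\le m!\,e^y$. They show that the $l$-th derivative of $F_Q$, for $l\ge1$, has total variation at most
\[
\eta\,C^l\,l!^{\nu+1}\int e^{2|\xi(z)|}\,\mathsf m_Q(dz),
\]
for a probability measure $\mathsf m_Q$ on $Q$ which does not depend on $\xi$. For arbitrary points $y_Q\in Q$ we have
\[
\mathbb E_{\mathcal T,s}\prod_{Q\in Y}e^{2|\xi(y_Q)|}\le2^{|Y|}\exp\Big(2\sum_{Q,Q'\in Y}|D_L(y_Q-y_{Q'})|\Big)\le C^{|Y|}.
\]
Let $l_Q$ be the degree of $Q$ in $\mathcal T$, and let $|\mathcal T|$ be the total length of the tree, measured between centres of cubes. We have shown that
\[
|\mathsf k(Y)|\le(C\eta)^{|Y|}\sum_{\mathcal T}e^{-3c_0|\mathcal T|}\prod_{Q\in Y}l_Q!^{\nu+1}.
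\]
The distances from a cube to $l$ other distinct cubes add up to at least $cl^{5/4}$. So one factor $e^{-c_0|\mathcal T|}$ absorbs the factorials, at the cost of $C^{|Y|}$. A second factor is at most $e^{-c_0\diam Y}$. By Cayley's formula, the third sums to at most $C^m$ over the sets of $m$ cubes containing a given one and over their trees. Let $\mathsf k'(Y)=\mathsf k(Y)/\prod_{Q\in Y}\mathsf k(\{Q\})$. For a small $\eta$, independent of $n$, $L$ and $\kappa$, we obtain
\[
\sum_{Y\ni Q,\ |Y|\ge2}|\mathsf k'(Y)|\,e^{|Y|+c_0\diam Y}\le1 .
\]

This is the hypothesis of the theorem of Koteck\'y and Preiss \cite{KP}. Its conclusion is that $\log\mathbb E\prod_QF_Q-\sum_Q\log\mathsf k(\{Q\})$ is a sum over connected families $\mathcal C$ of sets $Y$. The term $\varphi(\mathcal C)$ of a family depends analytically on the activities of its members only, and
\[
\sum_{\mathcal C\text{ covering }Q}|\varphi(\mathcal C)|\,e^{c_0\sum_{Y\in\mathcal C}\diam Y}\le1 .
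\]
Only the families covering all the $z_i$ depend on all the $a_i$. Cauchy's estimate, with $|a_i|=\eta/2n$ and $g\le g_0=\eta/2$, gives \eqref{eq:cluster} for linear $P_i$ and $l=0$, with $c=c_0$.

Coinciding points are allowed in this bound. A connected function of monomials is a sum of products of connected functions of their factors, over the partitions which connect all the monomials. So the bound holds for arbitrary $P_i$. Each $g$-derivative inserts a further entry $-\int\kappa(z)U(\xi(z))\,dz$, and half of the decay rate pays for these integrals. This proves \eqref{eq:cluster} with $c=c_0/2$.

If $\kappa_s$ interpolates linearly between two cutoffs, then
\[
\partial_s\langle F\rangle_{L,\kappa_s}=-g\int(\kappa_1-\kappa_0)(z)\,\langle F;U(\xi(z))\rangle_{L,\kappa_s}\,dz .
\]
Hence the moments converge as $\kappa\to1$, uniformly in $L$ and locally uniformly in the points. The limit is continuous, and it is translation invariant because it does not depend on the sequence of cutoffs. The bounds on the $g$-derivatives pass to the limit by the Arzel\`a--Ascoli theorem. For fixed $\kappa$ the moments converge as $L\to\infty$, since $D_L\to D_\infty$ locally uniformly. By uniformity the two limits can be exchanged. \qed

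\section{Bounds for the free evolution}\label{ap:free}

We prove Proposition \ref{pr:free}, adapting the argument of \cite{IO} to the dispersion relation $\ve$. Let $0\le\theta\le1$ be smooth, supported in a ball, and equal to $1$ on $\{\om\le E_2\}$. The difference
\[
(b(H_\ve)-z)^{-1}-\Gamma(\theta)(H_\ve-z)^{-1}
\]
vanishes where $H_\ve\le E_1$, and has modulus at most $4$ elsewhere. It is therefore enough to treat the second term, which we write as a time integral.

On the $n$-particle sector $w=\max_{i<j}w_{ij}$, where $w_{ij}=(1+|x_i-x_j|)^{-2}$. So $w$ is a sum of the $w_{ij}$ multiplied by characteristic functions. With $A_i(t)=\theta(p_i)e^{-it\ve(p_i)}$, it suffices to prove
\begin{equation}\label{eq:IO}
\int_\R\big|\langle f',w_{ij}A_1(t)\cdots A_n(t)\,w_{kl}f\rangle\big|\,dt\le C\|f'\|\,\|f\|,\qquad f,f'\in L^2(\R^{3n}).
\end{equation}

We use the dispersive estimate
\begin{equation}\label{eq:disp}
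\sup_x\Big|\int_{\R^3}e^{iqx-it\Psi(q)}h(q)\,dq\Big|\le C(1+|t|)^{-3/2}.
\end{equation}
It holds if $h$ is smooth and supported in a compact convex set on which $\Hess\Psi\ge c>0$. The constant depends only on $c$, on the size of the set, and on finitely many derivatives of $\Psi$ and $h$. Indeed, if $q_0$ minimizes $|\nabla\Psi-x/t|$ on the set, then $|\nabla\Psi(q)-x/t|\ge\frac c2|q-q_0|$ there. One estimates trivially where $|q-q_0|\lesssim|t|^{-1/2}$, and integrates by parts twice elsewhere.

For small $g$ we have $\Hess\ve\ge c$ on the ball supporting $\theta$, by Proposition \ref{pr:particle}. Note also that $(1+|x|)^{-2}\in L^2(\R^3)$. A convolution operator with bounded kernel, placed between two translates of this function, is thus Hilbert--Schmidt. There are three cases in \eqref{eq:IO}. In each of them, the factors $A_i$ of the particles not involved are contractions which commute with the other factors.

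\emph{Equal pairs.} Fix the total momentum $k=p_1+p_2$. Then $A_1A_2$ is a convolution in $x_1-x_2$, and \eqref{eq:disp} applies with $\Psi(q)=\ve(k/2+q)+\ve(k/2-q)$, uniformly in $k$. Hence $\|w_{12}A_1(t)A_2(t)w_{12}\|\le C(1+|t|)^{-3/2}$. The same bound holds with $\theta^2$ in place of $\theta$. By Young's inequality, the map $f\mapsto w_{12}A_1(\cdot)A_2(\cdot)f$ composed with its adjoint is then bounded, so that
\begin{equation}\label{eq:L2}
\int_\R\|w_{12}A_1(t)A_2(t)f\|^2dt\le C\|f\|^2 .
\end{equation}

\emph{Pairs with one common index.} We have $w_{12}A_1A_2A_3w_{13}=A_3(w_{12}A_1w_{13})A_2$. For fixed $x_2,x_3$, the middle factor has norm at most $C(1+|t|)^{-3/2}$, by \eqref{eq:disp} with $\Psi=\ve$.

\emph{Disjoint pairs.} We have $w_{12}A_1A_2A_3A_4w_{34}=(A_3A_4w_{34})(w_{12}A_1A_2)$. The integrand in \eqref{eq:IO} is thus at most
\[
\|w_{34}A_3(-t)A_4(-t)f'\|\ \|w_{12}A_1(t)A_2(t)f\| ,
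\]
and we conclude by \eqref{eq:L2} and the Schwarz inequality. \qed

\end{document}
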